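\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Cs}{\mathsf{C}}
\newcommand{\Ht}{\widetilde{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Fractional Calder\'on problem with a Lipschitz metric]{The Calder\'on problem for the fractional Schr\"odinger equation with an unknown Lipschitz metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that partial exterior measurements for $((-\Delta_g)^s+q)u=0$ determine the order $s$ and, up to a change of variables, both the metric $g$ and the potential $q$. The metric is only locally Lipschitz and need not be Euclidean at infinity, and $q$ is any complex potential in the critical space $L^{n/2s}$. The result holds in all dimensions $n\geq2$, and extends to complete weighted manifolds and to nonlocal perturbations in place of $q$. In that generality, Lipschitz continuity cannot be replaced by H\"older continuity when $n\geq3$. In the plane we also treat bounded measurable metrics. The proof rests on a moment problem in which the unperturbed resolvent appears as an atom, while the domain and the perturbation affect only the absolutely continuous part.
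\end{abstract}

\maketitle

\section{Introduction}\label{sec_intro}

Calder\'on's inverse problem \cite{Ca} asks for the coefficients of an elliptic equation, given the Cauchy data of its solutions. Ghosh, Salo and Uhlmann \cite{GSU} posed this question for the nonlocal equation $((-\Delta)^s+q)u=0$ in a bounded open set $\Omega$. They proved that a bounded potential, for which $0$ is not a Dirichlet eigenvalue, is determined by measurements on two arbitrary open subsets of the exterior. In their theorem the principal part of the equation is known. Here it is also unknown, and it has low regularity.

Let $g$ be a Riemannian metric on $\R^n$, $n\geq2$, such that
\begin{equation}\label{ellipticity}
C^{-1}I\leq g\leq CI\quad\text{for some }C>0,
\end{equation}
and for $0<s<1$ define $(-\Delta_g)^s$ by the spectral theorem. Let $\Omega\subset\R^n$ be bounded and open, let $q\in L^{n/2s}(\Omega;\mathbb C)$ be extended by zero, and let $W_1,W_2$ be nonempty open sets disjoint from $\Omega$. For $f\in C_c^\infty(W_1)$ consider the Dirichlet problem
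\begin{equation}\label{dirichlet}
((-\Delta_g)^s+q)u=0\text{ in }\Omega,\qquad u-f\in\Ht^s(\Omega),
\end{equation}
where $\Ht^s(\Omega)$ is the closure of $C_c^\infty(\Omega)$ in $H^s(\R^n)$. The measurements form the partial Cauchy data set
\[
\cC=\{(f,(-\Delta_g)^su|_{W_2})\,;\ f\in C_c^\infty(W_1),\ u\text{ solves \eqref{dirichlet}}\}.
\]
If $0$ is not a Dirichlet eigenvalue, $\cC$ is the graph of the partial Dirichlet-to-Neumann map. We do not need this assumption. Our main result is as follows.

\begin{Theorem}\label{thm_main}
Let $n\geq2$. For $j=1,2$, let $0<s_j<1$, let $g_j$ be a locally Lipschitz metric on $\R^n$ satisfying \eqref{ellipticity}, let $\Omega_j$ be bounded and open, and let $q_j\in L^{n/2s_j}(\Omega_j;\mathbb C)$. Let $W_1,W_2$ be open sets disjoint from $\Omega_1\cup\Omega_2$, and let $V\subset\R^n$ be a connected open set meeting both of them, with $g_1=g_2$ in $V\setminus(W_1\cap W_2)$.

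If $\cC_1=\cC_2$, then $s_1=s_2$ and there is a $C^1$ diffeomorphism $\Phi$ of $\R^n$ such that
\[
\Phi|_V=\mathrm{Id},\qquad g_1=\Phi^*g_2,\qquad q_1=q_2\circ\Phi\ \text{ a.e.}
\]
Moreover, $\Phi(\Omega_1)$ and $\Omega_2$ differ by a null set.
\end{Theorem}

When $W_1$ and $W_2$ intersect, one may take for $V$ a component of the intersection, and then the metrics are not assumed to agree anywhere. When they are disjoint, $V$ may be an arbitrarily thin tube joining them, and this tube may cross $\Omega_j$. The choice $g_1=g_2=I$, $V=\R^n$ gives \cite[Theorem 1.1]{GSU}.

We will deduce Theorem \ref{thm_main} from a more general statement. By a \emph{weighted manifold} $(M,g,\mu)$ we mean a connected smooth manifold without boundary, of dimension $n\geq2$, with a complete locally Lipschitz metric $g$ and a measure $\mu$ that has a positive locally Lipschitz density $\rho$ in each chart. Its Laplacian is
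\[
L=-\rho^{-1}\partial_i(\rho g^{ik}\partial_k\,\cdot\,).
\]
Two weighted manifolds \emph{agree on $V$} if $V$ is an open submanifold of both, on which the metrics and the measures coincide. We replace the potential by a bounded bilinear form $Q$ on $\Ht^s(\Omega)$, and call $Q$ \emph{admissible} if $L^s+Q:\Ht^s(\Omega)\to\Ht^s(\Omega)^*$ is Fredholm. The form need not be local, symmetric or of lower order, and $\Omega$ need not be bounded. The set $\cC$ is defined as before; see Section \ref{sec_prelim}.

\begin{Theorem}\label{thm_general}
Let $(M_j,g_j,\mu_j)$, $j=1,2$, be weighted manifolds that agree on a connected open set $V$, and let $W_1,W_2\subset V$ be nonempty and open. Let $0<s_j<1$, let $\Omega_j\subset M_j$ be open and disjoint from $W_1\cup W_2$, and let $Q_j$ be admissible. If $\cC_1=\cC_2$, then $s_1=s_2=:s$ and there is a $C^1$ diffeomorphism $\Phi:M_1\to M_2$ with
\begin{equation}\label{isomorphism}
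\Phi|_V=\mathrm{Id},\qquad g_1=\Phi^*g_2,\qquad\mu_1=\Phi^*\mu_2.
\end{equation}
It satisfies $\Phi^*\Ht^s(\Omega_2)=\Ht^s(\Omega_1)$ and $Q_1(\Phi^*v,\Phi^*w)=Q_2(v,w)$ for $v,w\in\Ht^s(\Omega_2)$.
\end{Theorem}

Any such $\Phi$ preserves the data, so the conclusion cannot be strengthened. For $n\geq3$ the theorem is false for metrics that are only H\"older continuous of every order less than one (Remark \ref{rem_sharp}). For isotropic coefficients there is no gauge, and in the plane no continuity is needed:

\begin{Corollary}\label{cor_scalar}
In Theorem \ref{thm_main}, replace $-\Delta_{g_j}$ by $-\nabla\cdot\gamma_j\nabla$ on $L^2(\R^n,dx)$, where the functions $\gamma_j$ are locally Lipschitz, lie between two positive constants, and agree in $V\setminus(W_1\cap W_2)$. Then $\cC_1=\cC_2$ implies $s_1=s_2$, $\gamma_1=\gamma_2$ and $q_1=q_2$.
\end{Corollary}

\begin{Theorem}\label{thm_plane}
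Suppose that $n=2$, that $\R^2\setminus V$ is bounded, and that $g_1=g_2=I$ in $V$. Then Theorem \ref{thm_main} holds for measurable metrics satisfying \eqref{ellipticity}, with $\Phi$ a bi-Lipschitz homeomorphism.
\end{Theorem}

For a known principal part, the theorem of \cite{GSU} has been extended to variable coefficients \cite{GLX}, to critical and distributional potentials \cite{RS}, and to local lower order perturbations \cite{CMRU}. Unknown fractional orders of a known smooth operator are recovered in \cite{LL}. In that setting there are also results with a single measurement \cite{GRSU} or a single observation point \cite{HaLi}, and stability estimates \cite{RS}. We do not improve on those here.

For an unknown principal part and $q=0$, smooth closed manifolds were recovered in \cite{FGKU}. The exterior problem with $q=0$ was solved in \cite{FGKRSU} for smooth metrics that are Euclidean outside a compact set and known in the whole exterior of $\Omega$, which is assumed smooth and connected. Theorem \ref{thm_main} contains that result. Conditional results for a scalar coefficient together with a potential are in \cite{LZ}.

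The closest earlier work is that of Feizmohammadi, Krupchyk and Uhlmann \cite{FKU2}. For known $s$, they determine a smooth closed manifold and a smooth potential from the Cauchy data of smooth solutions on one open set, thereby removing the geometric assumptions of \cite{FKU1}. They also announce a paper on simultaneous recovery from exterior data in Euclidean space. We have not seen it, and we claim no priority for the smooth Euclidean case. The new features here are the Lipschitz or measurable metrics, the unknown ends of the manifold, and the recovery, along with the metric, of the order, the domain and a singular or nonlocal perturbation, from possibly disjoint sets.

As in \cite{FKU2}, we recover the resolvent of $L$ by using a comparison principle twice, once on the observation side and once on the source side. The following form of the principle makes this possible for exterior Dirichlet data. It avoids the boundary regularity theory used in \cite{FGKRSU}.

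\begin{Theorem}\label{thm_separation}
Let two weighted manifolds agree on an open set $W$, let $0<s_j<1$, and let $u_j\in L^2(M_j)$ vanish in $W$. Suppose that
\[
w=(L_1^{s_1}u_1-L_2^{s_2}u_2)|_W
\]
solves $(L+\lambda_0)w=0$ in $W$ in the sense of distributions, for some $\lambda_0>0$. Then $w=0$, and for all $\lambda>0$,
\[
\sin(\pi s_1)\lambda^{s_1}(L_1+\lambda)^{-1}u_1=\sin(\pi s_2)\lambda^{s_2}(L_2+\lambda)^{-1}u_2\quad\text{in }W.
\]
\end{Theorem}

The second ingredient is the solution of Gel'fand's inverse problem at Lipschitz regularity.

\begin{Theorem}\label{thm_gelfand}
Let two weighted manifolds agree on an open set $V$, and let $W\subset V$ be nonempty and open. Suppose that
\begin{equation}\label{resolvents}
(L_1+\lambda)^{-1}h=(L_2+\lambda)^{-1}h\ \text{ in }V,\qquad h\in C_c^\infty(W),\ \lambda>0.
\end{equation}
Then there is a $C^1$ diffeomorphism $\Phi:M_1\to M_2$ satisfying \eqref{isomorphism}.
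\end{Theorem}

The moment argument behind Theorem \ref{thm_separation} comes from \cite{FGKU}. Its resolvent form, for one smooth operator and with $w=0$ as a hypothesis, is in \cite{LL}. The additional observation here is that $w$ enters the moment problem as a point mass at $\lambda_0$, which nothing else can cancel.

Theorem \ref{thm_gelfand} is proved by a version of the boundary control method \cite{BK}. This method has been applied to smooth complete manifolds \cite{HLOS}, to compact manifolds with $C^2_*$ metrics \cite{AKKLT}, and to compact $\mathrm{RCD}(K,N)$ spaces whose regular set has a Lipschitz Riemannian structure \cite{HoLu}. We assume no curvature bound, so geodesics may branch. For this reason we use distance functions as coordinates only at small scales, and identify the manifolds by continuation. Once the geometry is known, the perturbation is found by the Runge approximation argument of \cite{GSU,RS}.

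Section \ref{sec_prelim} sets up the direct problem. Section \ref{sec_unique} proves Theorem \ref{thm_separation} and unique continuation for waves, and Section \ref{sec_approx} gives the dual approximation results. Theorem \ref{thm_gelfand} is proved in Section \ref{sec_manifold}, and the inverse problem is solved in Section \ref{sec_inverse}. Section \ref{sec_plane} contains the proof of Theorem \ref{thm_plane}.

\section{Fractional Laplacian}\label{sec_prelim}

In Sections \ref{sec_prelim}--\ref{sec_approx}, $(M,g,\mu)$ is a weighted manifold. Functions are complex valued, and $(u,v)=\int uv\,d\mu$ is the bilinear pairing. We regard $L^2(E)$ as the subspace of functions in $L^2(M)$ that vanish a.e.\ outside $E$.

The Riemannian distance is $d$, its open balls are $B(x,r)$, and $N_T(O)=\{x\,;\,d(x,O)<T\}$. By the Hopf--Rinow theorem for length spaces, closed balls are compact and any two points are joined by a shortest curve. In particular $N_T(B(x,r))=B(x,r+T)$. Euclidean balls centred at the origin are denoted by $B_r$.

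\subsection{Sobolev spaces}
The operator $L$ is the nonnegative self-adjoint operator associated with the closure of the form $\int|\nabla u|_g^2\,d\mu$ on $C_c^\infty(M)$. Since it is real, functions of $L$ are symmetric for $(\,\cdot\,,\cdot\,)$. Its domain $D(L)$ is contained in $H^2_{\rm loc}$ and contains the compactly supported $H^2$ functions. We will use elliptic unique continuation \cite[Section 17.2]{Ho}: an $H^2_{\rm loc}$ solution of $(L+\lambda)u=0$ in a connected open set is zero if it vanishes in a nonempty open subset.

For $0<s<1$ put $H^s(M)=D(L^{s/2})$, with the graph norm, and
\[
\cE(u,v)=(L^{s/2}u,L^{s/2}v).
\]
The closure of $C_c^\infty(\Omega)$ in $H^s(M)$ is $\Ht^s(\Omega)$. It is a dense subspace of $L^2(\Omega)$. If $M=\R^n$ and $g,\rho$ are bounded above and below, then $D(L^{1/2})=H^1(\R^n)$, so $H^s(M)$ is the usual Sobolev space by interpolation.

\subsection{Resolvent formulas}
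Write $R(\lambda)=(L+\lambda)^{-1}$ and $\Cs(t)=\cos(t\sqrt L)$, so that
\begin{equation}\label{laplace}
R(\tau^2)=\tau^{-1}\int_0^\infty e^{-\tau t}\Cs(t)\,dt,\qquad\tau>0.
\end{equation}
By finite speed of propagation (see e.g.\ \cite{Si}), $\Cs(t)u$ is supported within distance $|t|$ of $\supp u$. Hence, if $W$ is open and $K\subset W$ is compact, there is $\delta>0$ such that
\begin{equation}\label{decay}
\norm{R(\lambda)u}_{L^2(K)}\leq\lambda^{-1}e^{-\delta\sqrt\lambda}\norm{u}_{L^2}\quad\text{whenever }u|_W=0.
\end{equation}
For $\varphi\in D(L)$ the spectral theorem gives
\begin{equation}\label{balakrishnan}
L^s\varphi=\frac{\sin\pi s}{\pi}\int_0^\infty\lambda^{s-1}(\varphi-\lambda R(\lambda)\varphi)\,d\lambda.
\end{equation}
For $u\in L^2(M)$ define $L^su$ by $(L^su,\varphi)=(u,L^s\varphi)$, $\varphi\in C_c^\infty(M)$. If $u|_W=0$, then \eqref{decay} and \eqref{balakrishnan} show that $L^su\in L^2_{\rm loc}(W)$, with
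\begin{equation}\label{offsupport}
L^su|_W=-\int_0^\infty\alpha_s(\lambda)R(\lambda)u|_W\,d\lambda,\qquad
\norm{L^su}_{L^2(K)}\leq C_K\norm{u}_{L^2}.
\end{equation}
Here $\alpha_s(\lambda)=\pi^{-1}\sin(\pi s)\lambda^s$.

\subsection{Dirichlet problem}
Let $X=\Ht^s(\Omega)$, let $Q$ be a bounded bilinear form on $X$, and define $P,P^t:X\to X^*$ by
\[
\langle Pv,z\rangle=\langle P^tz,v\rangle=\cE(v,z)+Q(v,z).
\]
We assume that $Q$ is admissible, that is, $P$ is Fredholm. Let $W_1,W_2$ be nonempty open sets disjoint from $\Omega$. A \emph{solution with exterior value} $f\in C_c^\infty(W_1)$ is a function $u=f+v$, with $v\in X$, such that
\begin{equation}\label{weak}
\langle Pv,z\rangle=-\cE(f,z),\qquad z\in X.
\end{equation}
The set $\cC$ consists of the pairs $(f,L^su|_{W_2})$, whose second entries lie in $L^2_{\rm loc}(W_2)$ by \eqref{offsupport}. It determines the corresponding set for any smaller $W_1,W_2$. Let $\cF\subset C_c^\infty(W_1)$ be the space of $f$ for which a solution exists.

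In Theorems \ref{thm_main} and \ref{thm_plane} and Corollary \ref{cor_scalar} we take $Q(v,z)=(qv,z)$, and this form is admissible. Indeed, $\cE(v,z)+(v,z)$ defines an isomorphism $X\to X^*$. Multiplication by a bounded function is compact $X\to X^*$ by Rellich's theorem. The same follows for $q-1\in L^{n/2s}(\Omega)$ by truncation, since $|(qv,z)|\leq C\norm{q}_{L^{n/2s}}\norm{v}_{H^s}\norm{z}_{H^s}$.

\begin{Lemma}\label{lem_fredholm}
{\rm(a)} An element of $X^*$ that vanishes on $\ker P$ has the form $v\mapsto\langle Pv,z\rangle$ with $z\in X$.

{\rm(b)} $\cF$ is the common kernel of the functionals $\cE(\,\cdot\,,\kappa)$, $\kappa\in\ker P^t$. Every linear functional on $C_c^\infty(W_1)$ that vanishes on $\cF$ is one of these.
\end{Lemma}
\begin{proof}
Part (a) and the description of $\cF$ follow from the closed range theorem. The last statement is linear algebra, because $\ker P^t$ is finite dimensional.
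\end{proof}

\section{Uniqueness properties}\label{sec_unique}

\subsection{The moment problem}

\begin{proof}[Proof of Theorem \ref{thm_separation}]
Put
\[
r(\lambda)=\big(\alpha_{s_1}(\lambda)R_1(\lambda)u_1-\alpha_{s_2}(\lambda)R_2(\lambda)u_2\big)|_W,\qquad
I_k=\lambda_0^kw+\int_0^\infty\lambda^kr(\lambda)\,d\lambda
\]
for $k=0,1,2,\dots$. The integrals converge in $L^2_{\rm loc}(W)$ by \eqref{decay}, and $I_0=0$ by \eqref{offsupport}. Let $\varphi\in C_c^\infty(W)$. Then $L\varphi$ is an $L^2$ function with compact support in $W$. Since $u_j|_W=0$, we have $(r(\lambda),L\varphi)=-\lambda(r(\lambda),\varphi)$, and by assumption $(w,L\varphi)=-\lambda_0(w,\varphi)$. Thus $(I_{k+1},\varphi)=-(I_k,L\varphi)$, and all $I_k$ vanish by induction.

This says that all moments of the complex measure
\[
\nu=(w,\varphi)\,\delta_{\lambda_0}+(r(\lambda),\varphi)\,d\lambda
\]
on $(0,\infty)$ are zero. By \eqref{decay}, $\int e^{c\sqrt\lambda}\,d|\nu|<\infty$ for some $c>0$. Hence $\int\cos(t\sqrt\lambda)\,d\nu(\lambda)$ is holomorphic for $|\operatorname{Im}t|<c$ and vanishes to infinite order at $t=0$. It is therefore identically zero, and $\nu=0$ by uniqueness of the Fourier transform. The atom and the absolutely continuous part of $\nu$ must vanish separately. Since $\varphi$ is arbitrary and $r$ is continuous, $w=0$ and $r(\lambda)=0$ for all $\lambda>0$.
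\end{proof}

\subsection{Waves}
We need Tataru's unique continuation theorem \cite{Ta} for time independent Lipschitz coefficients, whereas its usual statement assumes $C^1$ coefficients. We include a proof, without claiming the statement as new (cf.\ \cite{HoLu}). It combines a Gaussian transform in time, as in \cite{Ro}, with a classical elliptic Carleman estimate.

\begin{Lemma}\label{lem_carleman}
Let $0<b<a$ and $\phi(x)=x_1+\frac a2x_1^2-\frac b2(x_2^2+\dots+x_N^2)$ on $\R^N$. There are $r,\eps_0>0$ with the following property. Let $A=\nabla\cdot G\nabla+Z\cdot\nabla$, where $G$ is real symmetric, $\norm{G-I}_{W^{1,\infty}(B_r)}\leq\eps_0$, and $Z\in L^\infty$. Then for all large $\tau$ and all $v\in H^2$ with compact support in $B_r$,
\[
\norm{e^{\tau\phi}v}_{H^1}\leq\norm{e^{\tau\phi}Av}_{L^2}.
\]
\end{Lemma}
\begin{proof}
Put $z=e^{\tau\phi}v$, $Y=G\nabla\phi$, $p=Y\cdot\nabla\phi$, and let $\kappa$ be the constant $\Delta\phi+a+b$. Then
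\[
e^{\tau\phi}Av=S_1z+S_2z+O(|\nabla z|+\tau|z|),
\]
where $S_1z=\nabla\cdot G\nabla z+\tau^2pz$ and $S_2z=-2\tau Y\cdot\nabla z-\tau\kappa z$. For real $z$, integration by parts gives
\[
\int S_1z\,S_2z\,dx=\tau\int B^{kl}\partial_kz\,\partial_lz\,dx+\tau^3\int c\,z^2\,dx,
\]
with
\[
B^{kl}=2G^{ik}\partial_iY^l-\partial_i(Y^iG^{kl})+\kappa G^{kl},\qquad c=\nabla\cdot(pY)-\kappa p.
\]
Up to errors of size $O(r+\eps_0)$ in $L^\infty(B_r)$, we have $B=2\phi''+(a+b)I\geq(a-b)I$ and $c=a-b$. So for small $r$ and $\eps_0$,
\[
\norm{S_1z+S_2z}_{L^2}^2\geq(a-b)\big(\tau\norm{\nabla z}_{L^2}^2+\tau^3\norm{z}_{L^2}^2\big).
\]
This extends to complex $z$ because $S_1,S_2$ are real. The remainder is absorbed for large $\tau$.
\end{proof}

\begin{Lemma}\label{lem_local}
Let $w\in C^\infty(\R;H^2_{\rm loc}(M))$ solve $(\partial_t^2+L)w=0$. Let $\psi$ be smooth and real near $(t_0,x_0)$, with $\psi=0$ and $|\partial_t\psi|<|d_x\psi|_g$ at that point. If $\supp w\subset\{\psi\leq0\}$ near $(t_0,x_0)$, then $(t_0,x_0)\notin\supp w$.
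\end{Lemma}
\begin{proof}
Choose coordinates with $(t_0,x_0)=0$ and $g(0)=I$. After a rotation, a reflection of time if necessary, and multiplication of $\psi$ by a positive constant, $\psi=x_1-\beta t+O(t^2+|x|^2)$ with $0\leq\beta<1$. Fix $1<b<a$ with $a\beta^2<1$. Write $x=(x_1,x')$, and take the weight of Lemma \ref{lem_carleman} in the variables $(x,y)\in\R^{n+1}$,
\[
\phi(x,y)=x_1+\tfrac a2x_1^2-\tfrac b2(|x'|^2+y^2).
\]
Decrease $r$ so that $ar<1$, and so that $r<\beta$ if $\beta>0$. Let $\sigma(\zeta)=\beta\zeta+\zeta^2/2$ and
\begin{align*}
E(t,x,y)&=\phi(x,y)-\operatorname{Re}\sigma(t-iy)\\
&=(x_1-\beta t)\big(1+\tfrac a2(x_1+\beta t)\big)-\tfrac{1-a\beta^2}{2}t^2-\tfrac b2|x'|^2-\tfrac{b-1}{2}y^2.
\end{align*}
On the shell $\Sigma=\{r/2\leq|(t,x,y)|\leq r\}$ we have $E<0$ wherever $x_1\leq\beta t$. By compactness there is $\delta>0$ such that
\begin{equation}\label{shell}
E\leq-\delta\quad\text{on }\Sigma\cap\{x_1\leq\beta t+\delta\}.
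\end{equation}

Now replace $w,g,\rho$ by $w(\eps t,\eps x),g(\eps x),\rho(\eps x)$. For a sufficiently small fixed $\eps$, Lemma \ref{lem_carleman} applies to $A=\partial_y^2-L$, and $x_1\leq\beta t+\delta$ on $\supp w\cap\{|(t,x)|\leq r\}$. Let $\chi(t,x,y)$ be smooth, compactly supported in $B_r$, and equal to $1$ in $B_{r/2}$. Set
\[
v(x,y)=\int e^{-\tau\sigma(t-iy)}\chi(t,x,y)w(t,x)\,dt.
\]
Integration by parts in $t$ gives
\[
Av=\int e^{-\tau\sigma(t-iy)}\big((\partial_y+i\partial_t)^2-L\big)(\chi w)\,dt.
\]
The operator in parentheses annihilates $w$. Applied to $\chi w$, it thus gives an $L^2$ function that is independent of $\tau$ and supported in the set in \eqref{shell}. Hence $\norm{e^{\tau\phi}Av}_{L^2}\leq Ce^{-\delta\tau}$. By Lemma \ref{lem_carleman} and the trace theorem,
\[
\norm{e^{\tau\phi(\cdot,0)}v(\,\cdot\,,0)}_{L^2(\R^n)}\leq Ce^{-\delta\tau}.
\]

Fix a ball about $0\in\R^n$ on which $\phi(x,0)\geq-\delta/2$. For a test function $\eta$ supported in this ball, put $F(t)=\int\chi(t,x,0)w(t,x)\eta(x)\,dx$. The function
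\[
\tau\mapsto e^{\delta\tau/2}\int e^{-\tau\sigma(t)}F(t)\,dt
\]
is entire of exponential type, and it is bounded on the imaginary axis and on the positive real axis. By the Phragm\'en--Lindel\"of principle it is bounded in the right half plane. By the Paley--Wiener theorem, the image of the measure $F\,dt$ under $\sigma$ is supported in $[\delta/2,\infty)$.

If $\beta>0$, then $\sigma$ is injective on $[-r,r]$. So $F$ vanishes in a neighbourhood of $0$ that does not depend on $\eta$, and $w=0$ near the origin. If $\beta=0$, we obtain $F(t)+F(-t)=0$ for $t^2<\delta$, so $w$ is odd in $t$ near the origin. The same argument applies to $\partial_tw$. Thus $\partial_tw$ is both odd and even, hence zero, near the origin. Being odd and independent of $t$, $w$ vanishes there as well.
\end{proof}

\begin{Lemma}\label{lem_global}
Let $u\in L^2(M)$, let $O$ be a nonempty open set, and let $T>0$. If $\Cs(t)u=0$ in $O$ for $|t|<T$, then $u=0$ in $N_T(O)$.
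\end{Lemma}
\begin{proof}
Let $w(t)=\Cs(t)u$. By mollifying in $t$ and decreasing $T$ by an arbitrarily small amount, we may assume $w\in C^\infty(\R;D(L))$. For $\eps>0$ define
\[
h(x)=\inf\{(t^2+\eps^2)^{1/2}\,;\,(t,x)\in\supp w\}\in[\eps,\infty].
\]
This function is lower semicontinuous, and the infimum is attained when it is finite. Suppose that a smooth function $k$ satisfies $k\leq h$ near $x_0$, with equality at $x_0$. Then $|dk(x_0)|_g<1$, since otherwise Lemma \ref{lem_local} with $\psi=k(x)-(t^2+\eps^2)^{1/2}$ gives a contradiction.

A standard comparison argument now yields
\begin{equation}\label{lipschitz}
h(x)\leq h(x')+d(x,x'),\qquad x,x'\in M.
\end{equation}
Here are the details. Fix $c>1$. Around any point choose a coordinate ball $B_{4r}$ in which $|\xi|\leq c|\xi|_g$ for covectors and $|x-x'|\leq c\,d(x,x')$. Let $\theta$ be smooth on $[0,3r)$, with $\theta(\varrho)=c\varrho$ for $\varrho\leq2r$, $\theta'\geq c$, and $\theta(\varrho)\to\infty$ as $\varrho\to3r$. If $x,x'\in B_r$ and $h(x')<\infty$, then $h+\theta(|\cdot-x|)$ attains a finite minimum. By the preceding paragraph it can do so only at $x$. Hence $h(x)\leq h(x')+c^2d(x,x')$, which is also true if $h(x')=\infty$. Chaining this inequality along a shortest curve and letting $c\to1$ proves \eqref{lipschitz}.

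We have $h\geq T$ in $O$, and $h(x')=\eps$ if $(0,x')\in\supp w$. For such $x'$ it follows that $d(x',O)\geq T-\eps$. Let $\eps\to0$.
\end{proof}

\begin{Lemma}\label{lem_ucp}
Let $u\in L^2(M)$ and let $W$ be a nonempty open set.

{\rm(a)} If $R(\lambda)u=0$ in $W$ for all $\lambda>0$, then $u=0$.

{\rm(b)} If $0<s<1$ and $u=L^su=0$ in $W$, then $u=0$.
\end{Lemma}
\begin{proof}
In (a), formula \eqref{laplace} gives $\Cs(t)u=0$ in $W$ for all $t$, and Lemma \ref{lem_global} applies. Part (b) reduces to (a) by Theorem \ref{thm_separation} with $u_2=0$.
\end{proof}

\section{Approximation}\label{sec_approx}

The uniqueness results have two consequences by duality. The first is the Runge property of \cite{GSU,RS}, here without an eigenvalue condition.

\begin{Lemma}\label{lem_runge}
The space $\mathcal R=\{v\in X\,;\ f+v\text{ is a solution for some }f\in C_c^\infty(W_1)\}$ is dense in $X$.
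\end{Lemma}
\begin{proof}
Let $\ell\in X^*$ vanish on $\mathcal R$. Since $\ker P\subset\mathcal R$, Lemma \ref{lem_fredholm}(a) gives $\ell=P^tz$ with $z\in X$. By \eqref{weak}, $\cE(f,z)=0$ for $f\in\cF$. By Lemma \ref{lem_fredholm}(b), we may subtract an element of $\ker P^t$ from $z$ so that this holds for all $f\in C_c^\infty(W_1)$. Then $z=L^sz=0$ in $W_1$. Lemma \ref{lem_ucp}(b) gives $z=0$, so $\ell=0$.
\end{proof}

\begin{Lemma}\label{lem_control}
If $O$ is a nonempty open set and $T>0$, the functions $\Cs(t)f$ with $f\in L^2(O)$ and $|t|<T$ span a dense subspace of $L^2(N_T(O))$.
\end{Lemma}
\begin{proof}
They lie in $L^2(N_T(O))$ by finite speed of propagation. A function orthogonal to all of them vanishes in $N_T(O)$ by Lemma \ref{lem_global}.
\end{proof}

\section{Recovery of the manifold}\label{sec_manifold}

We prove Theorem \ref{thm_gelfand} by constructing a unitary equivalence of the two Laplacians and showing that it is induced by a map between the manifolds.

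\begin{Lemma}\label{lem_unitary}
If \eqref{resolvents} holds, there is a unitary map $U:L^2(M_1)\to L^2(M_2)$ such that
\begin{equation}\label{intertwine}
UL_1=L_2U,\qquad(Uu)|_V=u|_V\quad\text{for all }u\in L^2(M_1).
\end{equation}
Any such map satisfies $Uf=f$ for $f\in L^2(V)$.
\end{Lemma}
\begin{proof}
By \eqref{laplace}, $\Cs_1(t)h=\Cs_2(t)h$ in $V$ for $h\in C_c^\infty(W)$ and $t\in\R$. Since $2\Cs(t)\Cs(t')=\Cs(t+t')+\Cs(t-t')$, the inner products of the functions $\Cs_j(t)h$ with one another do not depend on $j$. These functions span a dense subspace of $L^2(M_j)$, by \eqref{laplace} and Lemma \ref{lem_ucp}(a). So $\Cs_1(t)h\mapsto\Cs_2(t)h$ extends to a unitary map $U$ that preserves restrictions to $V$. It intertwines the operators $\Cs_j(t)$, hence the resolvents, hence the $L_j$. The last statement follows from $\norm{Uf}_{L^2}=\norm{f}_{L^2}$.
\end{proof}

The next lemma replaces normal coordinates.

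\begin{Lemma}\label{lem_distance}
Fix a chart of a weighted manifold with $g(0)=I$, and let $0<c<1$. There is $\eps_0>0$ with the following property. Suppose that $0<|x_i|<\eps_0$ for $i=1,\dots,n$, and that the vectors $e_i=x_i/|x_i|$ satisfy $\max_i|e_i\cdot\xi|\geq c|\xi|$ for all $\xi\in\R^n$. Then $z\mapsto(d(x_i,z))_{i=1}^n$ is injective near $0$.
\end{Lemma}
\begin{proof}
Let $|\cdot|_z$ be the norm given by the matrix $g(z)$. Since $g$ is Lipschitz, we have, uniformly for small $z$ and $t$,
\begin{equation}\label{almostflat}
d(x,x')=(1+O(t))|x-x'|_z\quad\text{if }d(x,z),\,d(x',z)\leq t.
\end{equation}
Let $|z|\leq\eps_0\min_i|x_i|$, let $\gamma:[0,l]\to M$ be a unit speed shortest curve from $z$ to $x_i$, and put $\omega(t)=(\gamma(t)-z)/t$. For $t/2\leq t'\leq t\leq l$, the triangle with vertices $z,\gamma(t'),\gamma(t)$ has sides $t'$, $t-t'$, $t$ in the norm $|\cdot|_z$, up to errors $O(t^2)$. The law of cosines gives $|\omega(t)-\omega(t')|_z^2=O(t)$. Summing over dyadic intervals, we get $\omega(t)=\omega(l)+O(\sqrt l)$. Since $l=O(\eps_0)$ and $\omega(l)=e_i+O(\eps_0)$,
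\begin{equation}\label{straight}
\gamma(t)=z+te_i+O(t\sqrt{\eps_0}),\qquad0\leq t\leq l.
\end{equation}

Let $z'\neq z$ also satisfy $|z'|\leq\eps_0\min_i|x_i|$. Interchanging $z$ and $z'$ if necessary, we have $e_i\cdot(z'-z)\geq c|z'-z|$ for some $i$. Take $t=|z'-z|/c$, which is at most $l$ if $\eps_0$ is small. Then $|z'-z-te_i|^2\leq(1-c^2)t^2$. For small $\eps_0$, \eqref{almostflat} and \eqref{straight} give
\[
d(z',\gamma(t))\leq\big(\sqrt{1-c^2}+O(\sqrt{\eps_0})\big)t<t.
\]
Hence $d(x_i,z')<(l-t)+t=d(x_i,z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_gelfand}]
Let $U$ be given by Lemma \ref{lem_unitary}. By Lemma \ref{lem_control}, for nonempty open sets $O_j\subset M_j$ and $T>0$,
\begin{equation}\label{grow}
UL^2(O_1)=L^2(O_2)\quad\Longrightarrow\quad UL^2(N_T(O_1))=L^2(N_T(O_2)).
\end{equation}
Call $x\in M_1$ and $x'\in M_2$ \emph{partners} if $UL^2(B(x,r))=L^2(B(x',r))$ for all $r>0$. Let $\Gamma\subset M_1$ be the set of points that have a partner. Small balls about a point of $V$ are the same in both manifolds, so by \eqref{grow} each point of $V$ is its own partner.

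\emph{Step 1: $\Gamma$ is closed.} The spaces $L^2(B(x,r))$ and $L^2(B(z,r))$ are orthogonal exactly when $2r\leq d(x,z)$. Hence each $x\in\Gamma$ has only one partner $\Phi(x)$, and $\Phi:\Gamma\to M_2$ preserves distances. If $x_k\in\Gamma$ and $x_k\to x$, then $\Phi(x_k)$ converges to some $x'$ by completeness. With $r_k=r-d_1(x_k,x)=r-d_2(\Phi(x_k),x')$ we have
\[
B(x,r)=\bigcup_kB(x_k,r_k),\qquad B(x',r)=\bigcup_kB(\Phi(x_k),r_k).
\]
So $x$ and $x'$ are partners.

\emph{Step 2: $\Gamma=M_1$.} The interior $O$ of $\Gamma$ is nonempty. Suppose that $O\neq M_1$. Expanding a coordinate ball inside $O$ until it meets $\partial O$, we find a point $p\in\partial O$ on the boundary of such a ball. By Step 1, $p$ has a partner $p'$. Choose coordinates centred at $p$ and $p'$ with $g_1(p)=g_2(p')=I$. There are linearly independent unit vectors $e_1,\dots,e_n$ such that $x_i=\eps e_i\in O$ for all small $\eps>0$.

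Put $x_i'=\Phi(x_i)$, $x_0=p$ and $x_0'=p'$. Since $\Phi$ preserves distances, \eqref{almostflat} shows that the Gram matrix of the vectors $x_i'/|x_i'|$, $1\leq i\leq n$, tends to that of the $e_i$ as $\eps\to0$. So for a small fixed $\eps$, Lemma \ref{lem_distance} applies in both manifolds. The continuous maps
\[
D_1=(d_1(x_i,\cdot\,))_{i=0}^n:M_1\to\R^{n+1},\qquad D_2=(d_2(x_i',\cdot\,))_{i=0}^n:M_2\to\R^{n+1}
\]
are therefore injective on the closed balls $K_1,K_2$ of some radius $\eta>0$ about $p,p'$.

The Borel sets $A\subset\R^{n+1}$ for which the multiplication operators satisfy
\begin{equation}\label{joint}
U(1_A\circ D_1)U^{-1}=1_A\circ D_2
\end{equation}
form a $\sigma$-algebra. It contains the half spaces $\{y_i<r\}$, because $x_i$ and $x_i'$ are partners. Thus \eqref{joint} holds for all Borel sets. In particular $D_1(M_1)$ and $D_2(M_2)$ meet the same open sets. Both images are closed, since the $D_j$ are proper, so they are equal.

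We have $K_j=D_j^{-1}(\{y_0\leq\eta\})$. Hence $\Psi=D_2^{-1}\circ D_1$ is a homeomorphism $K_1\to K_2$, and it maps $B(p,\eta)$ onto $B(p',\eta)$. For open $E\subset B(p,\eta)$, \eqref{joint} with the $\sigma$-compact set $A=D_1(E)$ gives $UL^2(E)=L^2(\Psi(E))$. Let $z\in B(p,\eta)$ and $0<T<r$. Choose such a set $E$ containing $z$, with $\Psi(E)\subset B(\Psi(z),r-T)$. By \eqref{grow},
\[
UL^2(B(z,T))\subset L^2(N_T(\Psi(E)))\subset L^2(B(\Psi(z),r)).
\]
Let $T\to r$, and repeat the argument with the manifolds interchanged. This shows that $z$ and $\Psi(z)$ are partners. So $p\in O$, a contradiction.

\emph{Step 3: $U^{-1}$ is composition with $\Phi$.} By Step 2 and symmetry, $\Phi:M_1\to M_2$ is a distance preserving bijection, and it fixes $V$. Balls generate the Borel sets, so $U1_EU^{-1}=1_{\Phi(E)}$ for every Borel set $E$. In particular $\Phi$ and $\Phi^{-1}$ preserve null sets. The formula $m1_E=U^{-1}(1_{\Phi(E)})$, for bounded $E$, consistently defines $m\in L^2_{\rm loc}(M_1)$, and $m=1$ in $V$. Approximation by simple functions gives
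\[
U^{-1}u=m\,(u\circ\Phi),\qquad u\in L^2(M_2).
\]
For $\chi\in C_c^\infty(M_2)$ it follows from \eqref{intertwine} that
\begin{equation}\label{chain}
m\,(\chi\circ\Phi)\in D(L_1),\qquad L_1\big(m\,(\chi\circ\Phi)\big)=m\,\big((L_2\chi)\circ\Phi\big).
\end{equation}
Taking $\chi=1$ on large balls, we see that $m\in H^2_{\rm loc}$ and $L_1m=0$. Elliptic unique continuation, applied to $m-1$, gives $m\equiv1$. As $U$ is unitary, $\mu_1=\Phi^*\mu_2$.

The right side of the equation in \eqref{chain} is now bounded, so $\chi\circ\Phi\in C^1$ by elliptic regularity \cite[Section 8.11]{GT}. Thus $\Phi$ is $C^1$, and so is $\Phi^{-1}$ by symmetry. Since $\Phi$ preserves distances, \eqref{almostflat} gives $g_1=\Phi^*g_2$.
\end{proof}

\section{Inverse problem}\label{sec_inverse}

Objects belonging to the two problems carry the index $j=1,2$. A \emph{matched pair} consists of solutions $u_j=f+v_j$ with the same exterior value $f$ and with $L_1^{s_1}u_1=L_2^{s_2}u_2$ in $W_2$. If $\cC_1=\cC_2$, the space $\cF$ is the same for both problems, and every solution of either problem belongs to a matched pair.

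The main step removes the domains and the perturbations from the data.

\begin{Lemma}\label{lem_free}
Assume the hypotheses of Theorem \ref{thm_general}, including $\cC_1=\cC_2$. Then $s_1=s_2$, and \eqref{resolvents} holds for some nonempty open set $W\subset V$.
\end{Lemma}
\begin{proof}
Shrink $W_1,W_2$ to small coordinate balls with disjoint compact closures in $V$. Since $n\geq2$, the set $V\setminus\overline W_2$ is connected. Fix $\lambda>0$ and $h\in C_c^\infty(W_2)$, and put
\[
p_j=\alpha_{s_j}(\lambda)R_j(\lambda)h,\qquad\ell(v_1,v_2)=(v_1,p_1)-(v_2,p_2)\quad\text{for }v_j\in X_j.
\]
The members of a matched pair vanish in $W_2$. Theorem \ref{thm_separation} on $W_2$, together with the symmetry of the resolvents, gives $(u_1,p_1)=(u_2,p_2)$. In other words,
\begin{equation}\label{first}
(f,p_1-p_2)=-\ell(v_1,v_2)\quad\text{for every matched pair.}
\end{equation}

We next express the right side in terms of $f$. For $k\in C_c^\infty(W_2)$ let
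\[
m_k(v_1,v_2)=\cE_1(v_1,k)-\cE_2(v_2,k).
\]
Consider the finite dimensional space $\mathcal N=\ker P_1\times\ker P_2$. An element of $\mathcal N$ annihilated by all $m_k$ is a matched pair with $f=0$, so it is annihilated by $\ell$. Hence $\ell=m_k$ on $\mathcal N$ for some $k$. (If both $P_j$ are invertible, take $k=0$.) By Lemma \ref{lem_fredholm}(a) there are $z_j\in X_j$ with
\[
\ell(v_1,v_2)=m_k(v_1,v_2)+\langle P_1v_1,z_1\rangle-\langle P_2v_2,z_2\rangle\quad\text{on }X_1\times X_2.
\]
For a matched pair, $m_k(v_1,v_2)=-\cE_1(f,k)+\cE_2(f,k)$ and $\langle P_jv_j,z_j\rangle=-\cE_j(f,z_j)$. So \eqref{first} becomes
\[
(f,p_1-p_2)=\cE_1(f,z_1+k)-\cE_2(f,z_2+k),\qquad f\in\cF.
\]
By Lemma \ref{lem_fredholm}(b), this holds for all $f\in C_c^\infty(W_1)$ after an element of $\ker P_1^t$ is added to $z_1$. Thus
\[
p_1-p_2=L_1^{s_1}(z_1+k)-L_2^{s_2}(z_2+k)\quad\text{in }W_1.
\]
In $W_1$, the functions $z_j+k$ vanish and the left side is annihilated by $L+\lambda$. Theorem \ref{thm_separation}, now on $W_1$ and with $\lambda_0=\lambda$, shows that $p_1=p_2$ in $W_1$.

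The function $p=(p_1-p_2)|_V$ solves $(L+\lambda)p=(\alpha_{s_1}(\lambda)-\alpha_{s_2}(\lambda))h$ in $V$. By elliptic unique continuation it vanishes in $V\setminus\overline W_2$. Its extension by zero to $M_1$ is therefore in $D(L_1)$, and
\[
p=(\alpha_{s_1}(\lambda)-\alpha_{s_2}(\lambda))R_1(\lambda)h.
\]
If $s_1\neq s_2$, the scalar factor vanishes for only one $\lambda$. By continuity, $R_1(\lambda)h$ would then vanish in $W_1$ for all $\lambda>0$, contradicting Lemma \ref{lem_ucp}(a) when $h\neq0$. Hence $s_1=s_2$ and $p=0$. This is \eqref{resolvents} with $W=W_2$.
\end{proof}

\begin{Lemma}\label{lem_form}
In the situation of Lemma \ref{lem_free}, let $U$ be a unitary map satisfying \eqref{intertwine}. Then $UX_1=X_2$ and $Q_2(Uv,Uz)=Q_1(v,z)$ for $v,z\in X_1$.
\end{Lemma}
\begin{proof}
Write $s=s_1=s_2$. The map $U$ is an isometry of $H^s(M_1)$ onto $H^s(M_2)$. It commutes with complex conjugation, since it does so on the functions $R_1(\lambda)h$, $h\in L^2(V)$, whose span is dense by Lemma \ref{lem_ucp}(a). So it carries $\cE_1$ to $\cE_2$.

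For a matched pair, $Uu_1-u_2$ vanishes in $W_2$. For $h\in C_c^\infty(W_2)$ we have $Uh=h$, and hence
\[
\cE_2(Uu_1-u_2,h)=\cE_1(u_1,h)-\cE_2(u_2,h)=0.
\]
Lemma \ref{lem_ucp}(b) gives $Uu_1=u_2$. Since $Uf=f$, also $Uv_1=v_2$. Thus $U\mathcal R_1=\mathcal R_2$, and $UX_1=X_2$ by Lemma \ref{lem_runge}. For $z\in X_1$, \eqref{weak} now gives
\[
Q_1(v_1,z)=-\cE_1(u_1,z)=-\cE_2(u_2,Uz)=Q_2(Uv_1,Uz).
\]
The functions $v_1$ are dense in $X_1$ by Lemma \ref{lem_runge}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_general}]
Lemma \ref{lem_free} and Theorem \ref{thm_gelfand} give $s_1=s_2$ and a diffeomorphism $\Phi$ satisfying \eqref{isomorphism}. Apply Lemma \ref{lem_form} to $Uu=u\circ\Phi^{-1}$.
\end{proof}

For Theorem \ref{thm_main} we must still read off the metric where the measurement sets overlap. This is done in the usual way, with oscillating data.

\begin{Lemma}\label{lem_overlap}
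In the setting of Theorem \ref{thm_main} or Corollary \ref{cor_scalar}, with $g_j=\gamma_j^{-1}I$ in the latter case, $\cC_1=\cC_2$ implies $g_1=g_2$ in $W=W_1\cap W_2$.
\end{Lemma}
\begin{proof}
Let $0\neq\varphi\in C_c^\infty(W)$, let $\xi\neq0$ be a covector, and put $f_N=e^{iNx\cdot\xi}\varphi$. Omit the index $j$ for the moment. For $\psi\in C_c^\infty(W)$ we have $(N^{-2}L-|\xi|_g^2)(e^{iNx\cdot\xi}\psi)\to0$ in $L^2$ as $N\to\infty$. Approximating $\varphi/(|\xi|_g^2+\lambda)$ in $L^2$ by such $\psi$, we obtain
\[
(N^{-2}L+\lambda)^{-1}f_N-(|\xi|_g^2+\lambda)^{-1}f_N\to0\quad\text{in }L^2,\qquad\lambda>0.
\]
In \eqref{balakrishnan} for $N^{-2}L$ and $f_N$, the norm of the integrand is at most $C\lambda^{s-1}\min(1,\lambda^{-1})$. Dominated convergence gives
\begin{equation}\label{symbol}
N^{-2s}L^sf_N-|\xi|_g^{2s}f_N\to0\quad\text{in }L^2.
\end{equation}

By \eqref{offsupport}, the functionals $\cE_j(f_N,\cdot\,)$ are bounded in $X_j^*$. By Lemma \ref{lem_fredholm}(b), $f_N+e_N\in\cF$ for some bounded sequence $e_N$ in a fixed finite dimensional subspace of $C_c^\infty(W_1)$. As $P_1$ is Fredholm, there are matched pairs $f_N+e_N+v_{j,N}$ with $v_{1,N}$ bounded in $X_1$.

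Let $K\subset W\setminus\supp\varphi$ be a closed ball. By the matching condition and \eqref{offsupport}, $L_2^{s_2}v_{2,N}$ is bounded in $L^2(K)$. Also $P_2v_{2,N}$ is bounded, and $\norm{L_2^{s_2}\,\cdot\,}_{L^2(K)}$ is a norm on $\ker P_2$ by Lemma \ref{lem_ucp}(b). So $v_{2,N}$ is bounded in $X_2$. The matching condition and \eqref{offsupport} now show that $L_1^{s_1}f_N-L_2^{s_2}f_N$ is bounded in $L^2(\supp\varphi)$. By \eqref{symbol}, $s_1=s_2$ and $|\xi|_{g_1}=|\xi|_{g_2}$ on $\supp\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
By Lemma \ref{lem_overlap}, $g_1=g_2$ in all of $V$. Apply Theorem \ref{thm_general} with $\mu_j$ the Riemannian volume, $Q_j(v,z)=(q_jv,z)$, and the sets $W_1\cap V$, $W_2\cap V$. Taking $L^2$ closures in $\Phi^*X_2=X_1$ shows that $\Phi(\Omega_1)$ and $\Omega_2$ differ by a null set. The identity for the forms reads
\[
\int(q_1-q_2\circ\Phi)\,vz\,d\mu_1=0,\qquad v,z\in C_c^\infty(\Omega_1).
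\]
So $q_1=q_2\circ\Phi$ a.e.\ in $\Omega_1$, and both sides vanish a.e.\ outside $\Omega_1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_scalar}]
Repeat the preceding proof with $g_j=\gamma_j^{-1}I$ and $\mu_j=dx$. By \eqref{isomorphism}, $D\Phi$ is a conformal matrix with $|\det D\Phi|=1$, so it is orthogonal at each point. Hence $\Phi$ is a Euclidean isometry. It fixes the open set $V$, so $\Phi=\mathrm{Id}$.
\end{proof}

\begin{Remark}\label{rem_sharp}
Let $n\geq3$. Filonov \cite{Fi} constructed a real symmetric uniformly elliptic matrix $A$ on $\R^n$, H\"older continuous of every order less than one, such that $L=-\nabla\cdot A\nabla$ has a compactly supported eigenfunction $\phi$. Take $\phi$ real with $\norm{\phi}_{L^2}=1$, and let $\lambda>0$ be its eigenvalue. Let $\Omega$ be a ball containing $\supp\phi$, and put $Q_t(v,z)=t(v,\phi)(z,\phi)$ for $t\geq0$. These forms are admissible.

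Taking $z=\phi$ in \eqref{weak} gives $(\lambda^s+t)(v,\phi)=0$. So the solutions, and with them the Cauchy data, do not depend on $t$, although $Q_0=0$ and $Q_1\neq0$. Thus the Lipschitz hypothesis in Theorem \ref{thm_general} is optimal on the H\"older scale. The perturbation in this example is nonlocal, and we do not know whether Theorem \ref{thm_main} itself fails for H\"older metrics.
\end{Remark}

\section{Measurable metrics in the plane}\label{sec_plane}

We finally prove Theorem \ref{thm_plane}. We may assume $W_1,W_2\subset V$. The operator $L=-\Delta_g$ is defined by its quadratic form, and waves travel with bounded Euclidean speed. Hence \eqref{decay}, \eqref{offsupport} and Theorem \ref{thm_separation} remain valid for $W\subset V$, where $L=-\Delta$. The proofs of Lemmas \ref{lem_runge}, \ref{lem_unitary}, \ref{lem_free} and \ref{lem_form} use regularity outside $V$ only through Lemma \ref{lem_ucp}, for subsets of $V$. They therefore carry over once we have the following.

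\begin{Lemma}
Under the assumptions of Theorem \ref{thm_plane}, Lemma \ref{lem_ucp} holds for $W\subset V$.
\end{Lemma}
\begin{proof}
It suffices to prove (a). Let $\mathcal H$ be the closed space of all $u\in L^2$ with $R(\lambda)u|_W=0$ for every $\lambda>0$. By uniqueness of the Stieltjes transform, $F(L)u|_W=0$ for $u\in\mathcal H$ and all bounded Borel functions $F$. In particular $\mathcal H$ is invariant under $R(1)$.

For $u\in\mathcal H$, the function $e^{-y\sqrt L}u$ is harmonic in $V\times(0,\infty)$ and vanishes in $W\times(0,\infty)$. So it vanishes in $V\times(0,\infty)$, and $u=0$ in $V$. All elements of $\mathcal H$ are thus supported in one compact set, and $R(1)|_{\mathcal H}$ is compact by Rellich's theorem. If $\mathcal H\neq0$, then $L$ has a compactly supported eigenfunction. This is impossible, because uniformly elliptic divergence form equations in the plane with bounded measurable coefficients have the unique continuation property \cite{Al}.
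\end{proof}

In place of Theorem \ref{thm_gelfand} we use isothermal coordinates, as in \cite{Sy,ALP}, and products of harmonic functions, as in \cite{Ca}.

\begin{proof}[Proof of Theorem \ref{thm_plane}]
Lemmas \ref{lem_free} and \ref{lem_unitary} give $s_1=s_2$ and a unitary map $U$ satisfying \eqref{intertwine}. Identify $\R^2$ with $\mathbb C$. By the measurable Riemann mapping theorem there are quasiconformal homeomorphisms $F_j$ of $\mathbb C$, with $F_j(z)=z+O(1/z)$ at infinity, such that $F_j^*I$ is a.e.\ a positive multiple of $g_j$. The powers $F_j^k$, $k\geq0$, are weak solutions of $\Delta_{g_j}u=0$; see \cite[Chapters 5 and 16]{AIM}.

Let $D$ be a disc containing $\R^2\setminus V$, and let $\chi\in C_c^\infty(\R^2)$ equal $1$ near $\overline D$. Then $\chi F_1^k\in D(L_1)$, and $L_1(\chi F_1^k)\in C_c^\infty(V)$ is fixed by $U$. Hence
\[
H_k=U(\chi F_1^k)+(1-\chi)F_1^k
\]
is $g_2$-harmonic in $\R^2$ and equals $F_1^k$ in $V$. Since $H_1-F_2\to0$ at infinity, the maximum principle gives $H_1=F_2$. Thus $F_1=F_2$ in $V$. Now $H_k-F_2^k$ is $g_2$-harmonic with compact support, so $H_k=F_2^k$ for all $k$. As $U$ fixes $L^2(\R^2\setminus D)$, we obtain $U(1_DF_1^k)=1_DF_2^k$. By unitarity,
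\[
\int_DF_1^k\,\overline{F_1^l}\,d\mu_1=\int_DF_2^k\,\overline{F_2^l}\,d\mu_2,\qquad k,l\geq0.
\]
By the Stone--Weierstrass theorem, the image of $\mu_j|_D$ under $F_j$ does not depend on $j$. Outside $D$ the maps and the measures agree.

It follows that the quasiconformal map $\Phi=F_2^{-1}\circ F_1$ fixes $V$ and carries $\mu_1$ to $\mu_2$. It satisfies $\Phi^*g_2=c\,g_1$ a.e.\ for some positive function $c$, and preservation of area forces $c=1$. By \eqref{ellipticity}, $\Phi$ and $\Phi^{-1}$ have bounded weak derivatives, so $\Phi$ is bi-Lipschitz. The map $u\mapsto u\circ\Phi^{-1}$ is unitary and preserves the Dirichlet integral, so it satisfies \eqref{intertwine}. Lemma \ref{lem_form} now identifies the domains and the potentials, as in the proof of Theorem \ref{thm_main}.
\end{proof}

\end{document}
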